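# Tight Hamilton decompositions of dense hypergraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kühn and Osthus proved that $K_n^{(k)}$ decomposes into Hamilton Berge cycles if $k\ge4$, $n\ge30$ and $n\mid\binom nk$. We show that for fixed $k$ and large $n$ the cycles can be taken to be tight. This proves the Bailey–Stevens conjecture and the Baranyai–Katona wreath conjecture for $n\ge n_0(k)$, and the Kühn–Osthus conjecture on Hamilton $\ell$-cycles in full. More generally, the result holds for all regular $k$-graphs with degree divisible by $k$ and minimum codegree at least $(2/3+o(1))n$. The constant $2/3$ is optimal for $k=3$. We also remove the restriction $n\ge 30$ from the theorem on Berge cycles.

## 1. Introduction

A *$k$-graph* is a $k$-uniform hypergraph. It is *regular* if all vertices lie in the same number of edges. The *neighbours* of a $(k-1)$-set $S$ are the vertices $v$ for which $S\cup\{v\}$ is an edge, and their number is the *codegree* of $S$.

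Take a cyclic ordering $v_1,\dots,v_n$ of the vertices.

- A *Hamilton Berge cycle* consists of $n$ distinct edges $e_i\supseteq\{v_i,v_{i+1}\}$.
- A *tight Hamilton cycle* is the special case $e_i=\{v_i,\dots,v_{i+k-1}\}$.
- If $(k-\ell)\mid n$, then taking every $(k-\ell)$th edge of a tight Hamilton cycle gives a *Hamilton $\ell$-cycle*.

### Previous results

Bermond, Germa, Heydemann and Sotteau [5] conjectured that $K_n^{(k)}$ decomposes into Hamilton Berge cycles whenever $n\mid\binom nk$. The case $k=2$ is Walecki's theorem, and $k=3$ is due to Bermond and Verrall (see [13]). Kühn and Osthus [13] proved the conjecture for $k=4$, $n\ge30$ and for $k\ge5$, $n\ge20$. Javadi, Khodadadpour and Omidi [10] extended this to arbitrary cycle lengths for $n\ge108$. Bahmanian and Haghshenas [1] obtained almost regular Berge cycles for $k\ge\lceil n/2\rceil+2$.

Three conjectures ask for more rigid cycles.

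- Bailey and Stevens [2] conjectured that $n\mid\binom nk$ suffices for a decomposition into tight Hamilton cycles.
- Baranyai [4] and Katona conjectured that $K_n^{(k)}$ always decomposes into *wreaths*, that is, Hamilton $(k-\gcd(n,k))$-cycles.
- Kühn and Osthus [13, Conjecture 3] conjectured that for large $n$ the obvious divisibility conditions suffice for a decomposition into Hamilton $\ell$-cycles.

To my knowledge, for general $k$ these were known only approximately. The strongest approximate result, following earlier work such as [3], is due to Joos, Kühn and Schülke [12] (Theorem 4 below). Cheng, Glock and Lane [6] recently combined it with absorption. They decompose regular $k$-graphs with $k\mid n$ and codegrees at least $(1/2+o(1))n$ exactly into perfect matchings. Exact decompositions into tight cycles of bounded length are known for codegrees at least $(2/3+o(1))n$ [14, 17].

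### New results

Call an $n$-vertex $k$-graph *$\eta$-rich* if any three $(k-1)$-sets, not necessarily distinct, have at least $\eta n$ common neighbours.

**Theorem 1.** *For all $k\ge3$ and $\eta>0$ there is $n_0$ such that every $\eta$-rich regular $k$-graph on $n\ge n_0$ vertices, with degree divisible by $k$, decomposes into tight Hamilton cycles.*

Minimum codegree $(2/3+\varepsilon)n$ implies $3\varepsilon$-richness. For $k=3$ the constant $2/3$ cannot be lowered. Indeed, Piga and Sanhueza-Matamala [17, Theorem 1.4 and the remark ending §2] construct regular $3$-graphs with degree divisible by $3$ and codegrees at least $2n/3-5$ that have no decomposition into tight cycles.

**Corollary 2.** *Let $k\ge3$, $0\le\ell<k$ and $\eta>0$, and let $n$ be sufficiently large. An $\eta$-rich regular $k$-graph $G$ on $n$ vertices decomposes into Hamilton $\ell$-cycles if and only if $k-\ell$ divides $n$ and $n/(k-\ell)$ divides $|E(G)|$.*

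For $G=K_n^{(k)}$ this is the Kühn–Osthus conjecture. The case $\ell=k-1$ is the Bailey–Stevens conjecture for large $n$. The wreath conjecture for large $n$ also follows, since $k\binom nk=n\binom{n-1}{k-1}$ shows that $n/\gcd(n,k)$ divides $\binom nk$.

These results need $n$ large in terms of $k$. For Berge cycles we settle every case.

**Theorem 3.** *If $2\le k<n$ and $n\mid\binom nk$, then $K_n^{(k)}$ decomposes into Hamilton Berge cycles.*

Apart from textbook facts, we use one external result.

**Theorem 4** (special case of [12, Theorem 1.3]). *For all $k\ge2$ and $\eta,\varepsilon>0$ there are $\rho>0$ and $n_0$ with the following property. Let $H$ be a $k$-graph on $n\ge n_0$ vertices in which any two $(k-1)$-sets have at least $\eta n$ common neighbours and all vertex degrees are $(1\pm\rho)r$. Then $H$ contains $\lfloor(1-\varepsilon)r/k\rfloor$ edge-disjoint tight Hamilton cycles.*

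### Outline

We reserve a sparse random subgraph $X$, and build an absorber for all subgraphs of $X$ with a prescribed degree sequence. Theorem 4 covers most of the other edges. We cover the rest with the help of $X$, and absorb what remains of $X$.

The absorber is the main new ingredient. It consists of bounded-size gadgets that pass degree discrepancies to one another through a bounded-degree network. Its role is that of the omni-absorbers of Delcourt and Postle [7]. The use of a bounded-degree template is in the spirit of Montgomery [16].

## 2. Berge cycles: proof of Theorem 3

We use the matching method of [13], with a balanced choice of underlying cycles and a convexity argument.

If $k=n-1$, the hypergraph is itself a Hamilton Berge cycle. So let $k\le n-2$, and write $\binom nk/\binom n2=q+\theta$ with $q\ge1$ an integer and $0\le\theta<1$.

There is an infinite sequence of Hamilton cycles of $K_n$ such that, in every initial segment, the multiplicities of any two pairs differ by at most one. For odd $n$, repeat a Walecki decomposition. For even $n$, take perfect matchings $I,I'$ whose union is a Hamilton cycle. Then repeat the following block: a Walecki decomposition of $K_n-I$, the cycle $I\cup I'$, and a Walecki decomposition of $K_n-I'$.

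Let $M$ be the multigraph formed by the first $\binom nk/n$ cycles. Exactly $\theta\binom n2$ pairs have multiplicity $q+1$, and the others have multiplicity $q$. It suffices to match the $k$-sets bijectively to edges of $M$ that they contain. We check Hall's condition.

Let $\mathcal S$ be a family of $\binom sk$ $k$-sets, with $s\in[k,n]$ real, covering $y\binom n2$ pairs. Lovász's form of the Kruskal–Katona theorem [15, Problem 13.31] gives $y\binom n2\ge\binom s2$. Since $(s-i)/(n-i)$ is nonincreasing in $i$,
$$|\mathcal S|=\binom nk\prod_{i=0}^{k-1}\frac{s-i}{n-i}\le (q+\theta)y^{k/2}\binom n2 .$$
The covered pairs carry at least $(qy+\max\{0,y-1+\theta\})\binom n2$ edges of $M$. So it suffices to show that
$$(q+\theta)y^{k/2}\le qy+\max\{0,y-1+\theta\}\qquad(0\le y\le1).$$
The left side is convex, and the right side is linear on $[0,1-\theta]$ and on $[1-\theta,1]$. Equality holds at $0$ and $1$. At $y=1-\theta$ the inequality reads
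$$(1+\theta/q)(1-\theta)^{k/2-1}\le1 .$$
This holds if $\theta=0$, which includes $k=2$. It also holds if $k\ge4$, and if $k=3$ and $q\ge2$. For $k=3$ we have $q+\theta=(n-2)/3$ and $3\nmid n$, so only $n=7$ remains. There the left side is $\sqrt{25/27}<1$. ∎

## 3. Notation and embedding tools

From now on $k\ge3$ is fixed, all constants may depend on $k$, and all paths and cycles are tight. We write $a\ll b$ to mean that $a$ is sufficiently small in terms of $b$. Host $k$-graphs have vertex set $V=[n]$.

We identify a $k$-graph $F$ with its edge set, and write $d_F=\sum_{e\in F}\mathbf 1_e$ for its degree vector and $\Delta(F)$ for its maximum codegree. A set $J$ with $|J|<k$ lies in at most $\Delta(F)n^{k-1-|J|}$ edges of $F$. Deleting $F$ from an $\eta$-rich $k$-graph leaves an $(\eta-3\Delta(F)/n)$-rich one. We say that $H$ is *$\eta$-rich into $W$* if any three $(k-1)$-subsets of $V$ have at least $\eta n$ common neighbours in $W$. We abbreviate $K\cup\{u,v\}$ to $Kuv$, and so on.

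A *window* of a sequence is a set of $k$ consecutive terms. A *path* is a sequence of at least $k$ distinct vertices, and its edges are its windows. Its *ends* are the ordered tuples formed by its first $k-1$ and its last $k-1$ vertices.

Put $m=k(2k+1)$. Let $s,s'$ be ordered $(k-1)$-sets, possibly overlapping. A *connector* from $s$ to $s'$ is a sequence $w$ of $m$ distinct vertices outside $s\cup s'$ such that all windows of $sws'$ are edges. The following is a version of a connecting lemma of Joos and Kühn [11].

**Lemma 5.** *Let $1/n\ll c\ll\eta$. If $H$ is $\eta$-rich into $W$, then for all $s,s'$ there are at least $cn^m$ connectors from $s$ to $s'$ inside $W$.*

*Proof.* We choose $3k$ distinct vertices of $W\setminus(s\cup s')$. First choose $x_1,\dots,x_k$ and $y_k,\dots,y_1$ so that all windows of $sx_1\dots x_k$ and of $y_1\dots y_ks'$ are edges. Then choose $f_1,\dots,f_k$ in turn so that
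$$e_i=(f_1,\dots,f_i,x_{i+1},\dots,x_k),\qquad e_i'=(f_1,\dots,f_i,y_{i+1},\dots,y_k)\tag{1}$$
are edges for all $i$. The valid choices form a set $\mathcal T\subseteq V^{3k}$ of density at least $\delta=(\eta/2)^{3k}$.

Concatenate the blocks $e_0,e_1,\dots,e_k,e'_{k-1},\dots,e'_0$ to get a sequence $w$ of length $m$. Consecutive blocks differ in one position, so every window of $w$ equals a block as a set. Hence all windows of $sws'$ are edges, although $w$ repeats vertices. Let $\lambda(j)\in[3k]$ record which chosen vertex occupies position $j$ of $w$. Then $\lambda$ is injective on each window.

Take a uniformly random array $(v_{i,j})\in V^{[3k]\times[m]}$. Apply Jensen's inequality once for each row. This shows that, with probability at least $\delta^{m^{3k}}$, every choice of one entry from each row lies in $\mathcal T$. In that case $(v_{\lambda(j),j})_{j\le m}$ is a connector inside $W$, provided its terms are distinct. This sequence is uniform in $V^m$, and it has a repeated term with probability $O(1/n)$. ∎

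An *extension* of a vertex set $U$ is a $k$-graph built from the empty $k$-graph on $U$ by a sequence of the following operations:

- add a new vertex together with at most three edges containing it;
- add a connector on $m$ new vertices, with its edges, between two existing ordered $(k-1)$-sets.

Every edge of an extension contains a new vertex. An *embedding* of an extension into $H$ is an injective vertex map that fixes $U$ and sends edges to edges.

Applying richness and Lemma 5 one operation at a time gives the following.

**Lemma 6.** *Let $1/n\ll c\ll\eta,1/h$, and let $H$ be $\eta$-rich into $W$. An extension of $U\subseteq V$ with at most $h$ vertices, $b$ of them new, has at least $cn^b$ embeddings with all new vertices in $W$. In a uniformly random such embedding, any $j$ given new vertices therefore take given values with probability at most $n^{-j}/c$.*

If $Q$ is a sequence of $2k-2$ vertices, let $Q[w]$ be obtained by inserting $w$ in the middle. This is the absorber of Rödl, Ruciński and Szemerédi [18]. The paths $Q$ and $Q[w]$ are edge-disjoint, have the same ends, and satisfy
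$$d_{Q[w]}-d_Q=k\mathbf 1_w.\tag{2}$$
Moreover, $Q\cup Q[w]$ is an extension of $\{w\}$: add the vertices of $Q$ in order, each with at most two edges.

We use the following tail bound. Suppose $\xi_1,\xi_2,\ldots\in[0,h]$ are revealed in turn, and $\mathbb E[\xi_i\mid\text{past}]\le a_i$ for constants $a_i$ with $\sum a_i\le\nu n/4$. Then
$$\mathbb P\Big(\sum\xi_i>\nu n\Big)\le e^{-\nu n/(2h)}.\tag{3}$$
Indeed, $e^x\le1+2x$ on $[0,1]$ gives $\mathbb E\exp(\sum\xi_i/h)\le e^{\nu n/(2h)}$, and Markov's inequality applies.

**Lemma 7 (packing).** *Let $1/n\ll\mu\ll\nu,\eta,1/h$, and let $H$ be $\eta$-rich. Let $T_i$ be extensions of sets $U_i\subseteq V$, each with at most $h$ vertices. Suppose that for every $J\subseteq V$ with $0\le|J|<k$ there are at most $\mu n^{k-|J|}$ pairs $(i,f)$ with $f\in T_i$ and $f\cap U_i=J$. Then the $T_i$ have edge-disjoint embeddings in $H$ whose union has maximum codegree at most $\nu n$.*

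*Proof.* We may assume $\nu\le\eta/6$. Embed the $T_i$ in turn, each uniformly at random among the unused edges, and stop if some codegree of the used graph exceeds $\nu n$. Until then the unused graph is $\eta/2$-rich.

Fix a $k$-set $g$. By Lemma 6, an edge $f\in T_i$ with $f\cap U_i=J$ is mapped to $g$ with conditional probability at most $k!\,n^{|J|-k}/c$, and only if $J\subseteq g$. These bounds sum to at most $2^kk!\mu/c\le\nu/4$. Each $(k-1)$-set lies in at most $n$ sets $g$, and each step raises its codegree by at most $h$. By (3) and a union bound, with high probability no codegree ever exceeds $\nu n$. ∎

## 4. Completing paths to Hamilton cycles

A *bundle* is a list of vertex-disjoint paths. The next lemma uses a random greedy scheme similar to that of [12].

**Lemma 8 (completion).** *Let $1/n\ll\mu\ll\beta\ll\nu,\eta,1/h$. Let $H$ be $\eta$-rich, with vertex degrees differing by at most $\mu n^{k-1}$. Let $\mathcal B$ be a family of bundles on $V$, edge-disjoint from each other and from $H$, each with at most $h$ vertices. Suppose that every vertex lies in at most $\mu n^{k-1}$ bundles, and that every $(k-1)$-set underlies at most $\mu n$ ends of their paths.*

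*Then for every integer $t\in[\beta n^{k-1},2\beta n^{k-1}]$ there is $Y\subseteq H$ with $\Delta(Y)\le\nu n$ such that $Y\cup E(\mathcal B)$ decomposes into $t$ Hamilton cycles. Moreover, the paths of any one bundle are segments of the same cycle.*

*Proof.* Assume $\nu\le\eta/6$, and choose $\alpha$ with $\beta\ll\alpha\ll\nu,\eta,1/h$.

Distribute the bundles into $t$ classes, some possibly empty. Each class should consist of vertex-disjoint bundles and span at most $\alpha n$ vertices. This can be done greedily: a bundle meets at most $h\mu n^{k-1}$ others, and at most $2\mu n^{k-1}/\alpha$ classes can span more than $\alpha n/2$ vertices.

We complete the classes to Hamilton cycles in $t$ rounds. Let $Y$ be the set of edges of $H$ used so far, and stop if $\Delta(Y)>\nu n$. At the start of a round, $H'=H\setminus Y$ is $\eta/2$-rich. Its vertex degrees differ by at most $(\mu+2k\beta)n^{k-1}\le\alpha n^{k-1}$.

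Let $P_1,\dots,P_q$ be the paths of the current class. Fix a set $W$ of at most $2\alpha n$ vertices, disjoint from these paths, such that $H'$ is $\alpha\eta/4$-rich into $W$. By Chernoff's bound, a random subset of density $\alpha$ works. Now proceed in $H'$ as follows.

1. For each $w\in W$ in turn, embed a copy of $Q_w\cup Q_w[w]$ uniformly at random. New vertices must avoid $W$, the $P_j$, and all vertices chosen earlier in this round.

2. List the paths $Q_w[w]$ and $P_j$ in a fixed order that begins and ends with paths of the first kind. Join consecutive paths by uniformly random connectors, under the same restriction. This gives a path $P$ on $O_k(\alpha n)$ vertices. Throughout steps 1 and 2, $H'$ is $\eta/4$-rich into the set of available vertices, so Lemma 6 applies.

3. The $k$-graph $H'[V\setminus V(P)]$ is $\eta/4$-rich. Its degrees are $\Omega_k(\eta n^{k-1})$ and differ by $O_k(\alpha n^{k-1})$. By Theorem 4 with $\varepsilon=1/2$, it has $\Omega_k(\eta n^{k-1})$ edge-disjoint Hamilton cycles. Choose one of these uniformly at random, and cut it at a uniformly random place to get a path $P'$.

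4. Join $P$ to $P'$, and $P'$ back to $P$, by two disjoint connectors inside $W$, chosen in turn uniformly at random. For each of the $2m$ vertices $w$ in these connectors, replace $Q_w[w]$ by $Q_w$ in $P$.

The result is a Hamilton cycle containing the $P_j$ as segments. Its other edges lie in $H'$, and we add them to $Y$.

It remains to bound $\Delta(Y)$. Condition on the earlier rounds and fix a $k$-set $g$. Implicit constants now depend only on $k,\alpha,\eta$.

In step 1, an edge containing $w$ equals $g$ with probability $O(n^{1-k})$, and only if $w\in g$. Each of the $O(n)$ other edges equals $g$ with probability $O(n^{-k})$. In step 3, edge-disjointness gives $\mathbb P(g\in P')=O(n^{1-k})$.

Every end of a path $Q_w[w]$ takes any given value with probability $O(n^{1-k})$. The same holds for $P'$: a $(k-1)$-set is consecutive on at most $n$ of the cycles in step 3, and the cut must fall next to it. Hence any $j$ given entries of such an end take given values with probability $O(n^{-j})$.

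Each of the $O(n)$ connector edges consists of connector vertices and some vertices of at most one end. So it equals $g$ with probability $O(n^{-k})$, unless it meets an end of some $P_j$ in a nonempty set $J$. In that case the probability is $O(n^{|J|-k})$, and it is zero unless $J\subseteq g$.

Thus $g$ is added to $Y$ in this round with probability
$$O\Big(n^{1-k}+\sum_s\ \sum_{\emptyset\ne J\subseteq s\cap g}n^{|J|-k}\Big),$$
where $s$ runs over the ends of $P_1,\dots,P_q$. Over all rounds, each $J$ lies in at most $\mu n^{k-|J|}$ ends. So these bounds sum to $O(\beta+\mu)\le\nu/4$. Each round raises any codegree by at most $2$. By (3) and a union bound, with high probability $\Delta(Y)\le\nu n$ throughout. ∎

## 5. Switches

The *shape* of a bundle consists of its total vertex set and the list of the initial and terminal ends of its paths. We use the following observation.

> $(*)$ Suppose the paths of a bundle are segments of a Hamilton cycle. Replacing them by the paths of a bundle of the same shape gives a Hamilton cycle in which all other edges are unchanged.

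Call $k$-graphs $F_1,\dots,F_t$ *interchangeable* if each $F_i$ has an edge-decomposition into bundles $B_{i1},\dots,B_{ir}$ such that the shape of $B_{ij}$ does not depend on $i$.

Let $Z,Z'$ be edge-disjoint $k$-graphs, and let $U=V(Z\cup Z')$ be the set of vertices covered by their edges. A *switch* for $(Z,Z')$ is an extension $T$ of $U$ such that $T\cup Z$ and $T\cup Z'$ are interchangeable.

**Gluing.** Let $T_0$ be an extension of $U$. Suppose there are partitions $T_0\cup Z=\bigsqcup Z_i$ and $T_0\cup Z'=\bigsqcup Z_i'$ such that each $(Z_i,Z'_i)$ has a switch $T_i$. Give each $T_i$ its own new vertices. Then $T_0\cup\bigcup T_i$ is a switch for $(Z,Z')$.

An extension of $V(\Omega)$ is *local to $\Omega$* if each of its edges meets $V(\Omega)$ in a subset of an edge of $\Omega$.

**Lemma 9.** *If $Z,Z'$ are edge-disjoint and $d_Z=d_{Z'}$, then $(Z,Z')$ has a switch that is local to $Z\cup Z'$.*

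*Proof.* We treat increasingly general cases. Locality is only needed in the last.

**Step 1: $Z=\{Kua,Kvb\}$ and $Z'=\{Kva,Kub\}$.** Here $|K|=k-2$, and $u,v,a,b\notin K$ are distinct.

Order $K$ arbitrarily. With new vertices $x_i,y_i$, put
$$Q=x_1\dots x_{k-1}Ka,\qquad Q'=x_1\dots x_{k-1}Kb,\qquad Q''=y_1\dots y_{2k-2}.$$
Let $T$ consist of all edges $Su$ and $Sv$, where $S\neq Ka$ is a set of $k-1$ consecutive terms of $Q$ or of $Q''$. This is an extension: add $x_{k-1},\dots,x_1,y_1,\dots,y_{2k-2}$ in this order, each with at most two edges.

The graph $T\cup Z$ decomposes into the bundles $(Q[u],Q''[v])$ and $(Q'[v],Q''[u])$. Exchanging $u$ and $v$ preserves both shapes and gives a decomposition of $T\cup Z'$.

**Step 2: even cycles.** Let $|K|=k-2$ and $r\ge2$, and let $c_1,\dots,c_{2r}\notin K$ be distinct. Write $\langle K;c_1,\dots,c_{2r}\rangle$ for the pair
$$\big(\{Kc_1c_2,Kc_3c_4,\dots,Kc_{2r-1}c_{2r}\},\ \{Kc_2c_3,Kc_4c_5,\dots,Kc_{2r}c_1\}\big).$$
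This pair has a switch, by induction on $r$. The case $r=2$ is Step 1. For $r\ge3$, add a new vertex $w$ with edges $Kwc_1,Kwc_3,Kwc_5$, and glue switches for
$$\langle K;c_1,c_2,c_3,w\rangle,\quad\langle K;c_3,c_4,c_5,w\rangle,\quad\langle K;c_5,\dots,c_{2r},c_1,w\rangle.$$

**Step 3: $Z=\{Kxx'u,Kyy'v\}$ and $Z'=\{Kxx'v,Kyy'u\}$.** Here $|K|=k-3$, and the six other vertices are distinct and lie outside $K$.

Let $T_0$ be obtained by adding four new vertices in the following order.

| New vertex | Edges |
|---|---|
| $a$ | $Kxua,\ Kyua$ |
| $a'$ | $Kxva',\ Kyva'$ |
| $b$ | $Kxab,\ Kyab,\ Kxyb$ |
| $b'$ | $Kxa'b',\ Kya'b',\ Kxyb'$ |

Consider the four pairs
$$\langle Kx;u,x',v,a',b',y,b,a\rangle,\qquad\langle Ky;v,y',u,a,b,x,b',a'\rangle,$$
$$\langle Ka;x,u,y,b\rangle,\qquad\langle Ka';y,v,x,b'\rangle.$$
Their first members partition $T_0\cup Z$, and their second members partition $T_0\cup Z'$. Apply Step 2 and glue.

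**Step 4: $Z=\{Au,Sv\}$ and $Z'=\{Av,Su\}$.** Here $A=\{a_1,\dots,a_{k-1}\}$ and $S=\{s_1,\dots,s_{k-1}\}$ are disjoint, and $u\neq v$ lie outside both.

Put $t_0=a_1$ and $t_{k-2}=s_{k-1}$, and let $t_1,\dots,t_{k-3}$ be new vertices. Define
$$A_i=\{s_1,\dots,s_i,t_i,a_{i+2},\dots,a_{k-1}\}\qquad(0\le i\le k-2).$$
Then $A_0=A$, $A_{k-2}=S$ and $|A_{i-1}\cap A_i|=k-3$. Add each new $t_i$ with the edges $A_iu$ and $A_iv$. Now glue the switches from Step 3 for the pairs $(\{A_{i-1}u,A_iv\},\{A_{i-1}v,A_iu\})$, where $1\le i\le k-2$.

**Step 5: the general case.** A *move of kind $(u,v)$* is an ordered pair of edges $Au\to Av$ with $u\ne v$. Its *source* is $Au$ and its *target* is $Av$.

Since $|Z|=|Z'|$, we can pair each $e\in Z$ with its own $e'\in Z'$. Write $e=\{x_1,\dots,x_k\}$ with $x_k\notin e'$, and $e'=\{y_1,\dots,y_k\}$. For each such pair add new vertices $f_1,\dots,f_k$, where $f_i$ comes with the edges $e_i,e_i'$ defined in (1). This gives a sequence of distinct edges
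$$e=e_0\to e_1\to\dots\to e_k=e'_k\to e'_{k-1}\to\dots\to e_0'=e'.$$
Call these moves *primary*. Since $d_Z=d_{Z'}$, each vertex is removed by as many primary moves as add it.

Add a new vertex $o$ with no edges. For each primary move $\sigma$, of kind $(u,v)$ say, add a set $S_\sigma$ of $k-1$ new vertices. The last of these comes with the three edges $S_\sigma u$, $S_\sigma v$ and $S_\sigma o$. Introduce three more moves
$$S_\sigma v\to S_\sigma u\to S_\sigma o\to S_\sigma v.$$
Let $T_0$ be the extension built so far. The sources of all moves partition $T_0\cup Z$, and the targets partition $T_0\cup Z'$.

Pair each primary move $\sigma$ with $S_\sigma v\to S_\sigma u$. For each vertex $w$ there are equally many moves of kinds $(w,o)$ and $(o,w)$; pair these arbitrarily. Two moves paired in this second way use different sets $S_\sigma$, because no move both removes and adds $w$. So every pair has the form $Au\to Av$, $Sv\to Su$ with $A\cap S=\emptyset$. Apply Step 4 to every pair and glue.

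Finally we check locality. For each pair of moves, the vertices of its four edges that lie in $V(Z\cup Z')$ are contained in a single edge of $Z\cup Z'$. For a pair containing a primary move this edge is $e$ or $e'$, and for any other pair there is at most one such vertex. Every edge of the switch consists of vertices of one such pair and new vertices. Hence the switch is local. ∎

We next allow any number of alternatives, which may overlap.

**Lemma 10.** *Let $\Omega$ be a $k$-graph, and let $Z_1,\dots,Z_t\subseteq\Omega$ be distinct subgraphs with the same degree vector. Then there is an extension $T$ of $V(\Omega)$, local to $\Omega$, such that $T\cup Z_1,\dots,T\cup Z_t$ are interchangeable. The number of vertices of $T$ is bounded in terms of $|\Omega|$ and $k$.*

*Proof.* For each edge $\{x_1,\dots,x_k\}\in Z_1$, add a connector from $(x_2,\dots,x_k)$ to $(x_1,\dots,x_{k-1})$. This closes the edge into a cycle. Let $C$ be the set of added edges. All degrees in $Z_1\cup C$ are divisible by $k$. So there are vertices $w_1,\dots,w_r$, not necessarily distinct, with
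$$d_{Z_i\cup C}=k\sum_{j=1}^r\mathbf 1_{w_j}\quad\text{for every } i.$$

For $i\in[t]$ and $j\in[r]$, add a sequence $Q_{ij}$ of $2k-2$ new vertices, with the edges of $Q_{ij}$ and of $Q_{ij}[w_j]$. Put $B_i=\bigcup_jQ_{ij}[w_j]$ and $B_i'=\bigcup_jQ_{ij}$. By (2), the edge-disjoint graphs $B_i$ and $Z_i\cup C\cup B_i'$ have the same degree vector. Let $T_i$ be a switch for them from Lemma 9, on its own new vertices. Set
$$T=C\cup\bigcup_i(B_i\cup B'_i\cup T_i).$$
Every edge of $C$, $B_i$ or $B_i'$ meets $V(\Omega)$ inside an edge of $\Omega$. By the locality of $T_i$, so does every edge of $T_i$.

For each $s\in[t]$, the graph $T\cup Z_s$ is the edge-disjoint union of

- the bundles $(Q_{1j},\dots,Q_{sj}[w_j],\dots,Q_{tj})$ for $j\in[r]$, where $w_j$ is inserted only in the $s$th path;
- the graph $T_s\cup Z_s\cup C\cup B_s'$;
- the graphs $T_i\cup B_i$ for $i\ne s$.

The shapes of the bundles in the first item do not depend on $s$. For each $i$, the two possible parts containing $T_i$ are interchangeable. Hence the graphs $T\cup Z_s$ are interchangeable.

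The size bound holds because, given $|\Omega|$ and $k$, there are only finitely many configurations $(\Omega,Z_1,\dots,Z_t)$ up to isomorphism. ∎

## 6. The absorber

Let $X$ be a $k$-graph on $[n]$. Its *nodes* are the edges of $X$, together with *auxiliary nodes* $\{u,v,v+1\}$ for $1\le u<v<n$. When $k=3$, an auxiliary node is regarded as distinct from an edge on the same vertices.

**Lemma 11 (routing).** *There is a loopless directed multigraph on the nodes, with a vector $\tau_a\in\mathbb Z^n$ for each arc $a$, such that the following hold.*

1. *Every node meets $O_k(1)$ arcs.*
2. *Each $\tau_a$ has the form $\mathbf 1_u-\mathbf 1_v$ or $k\mathbf 1_v$, and its support lies in both end nodes of $a$.*
3. *Suppose the numbers $z_x\in\{-1,0,1\}$ vanish on auxiliary nodes and satisfy $\sum_xz_x\mathbf 1_x=0$. Then there is a set $F$ of arcs such that every node $x$ satisfies*
$$z_x\mathbf 1_x+\sum_{a\in F\text{ into }x}\tau_a-\sum_{a\in F\text{ out of }x}\tau_a=0.\tag{4}$$

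*Proof.* We use a standard fact: every finite set carries a multigraph, with maximum degree at most an absolute constant, in which each cut $(S,S^c)$ has at least $\min\{|S|,|S^c|\}$ edges. To obtain one, take a bounded-degree expander [9] and repeat its edges.

First we define undirected *links*.

- For each pair $u<v$, join the nodes containing both $u$ and $v$ by a path of links of type $\mathbf 1_u-\mathbf 1_v$.
- For each $v$, join the nodes containing $v$ by an expander as above, with links of type $k\mathbf 1_v$.

Every node meets $O_k(1)$ links.

Give each node $x$ the balance $b_x=z_x\mathbf 1_x$. *Sending a unit* from $x$ to $y$ along a link of type $\tau$ subtracts $\tau$ from $b_x$ and adds it to $b_y$. This preserves three properties: $b_x$ is supported on $x$, the coordinate sum of $b_x$ is divisible by $k$, and $\sum_xb_x=0$.

We show that all balances can be made zero by sending $O_k(1)$ units along each link. Replacing each link by that many arcs in each direction then proves the lemma.

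*Clearing modulo $k$.* Treat the coordinates $u=1,\dots,n$ in order. Suppose that all coordinates smaller than $u$ vanish modulo $k$ at every node. At a node whose largest element is $u$, the $u$-coordinate then vanishes modulo $k$ as well, by the condition on coordinate sums.

The other nodes containing $u$, if there are any, are connected by the links of types $\mathbf 1_u-\mathbf 1_v$ with $v>u$. Indeed, the auxiliary node $\{u,v,v+1\}$ lies on the paths for both $\{u,v\}$ and $\{u,v+1\}$. Take a spanning tree of these links. Working from the leaves to the root, send at most $k-1$ units along each tree link so as to clear the $u$-coordinates modulo $k$. The root is cleared automatically, since $\sum_xb_x=0$. Smaller coordinates are not affected.

Each link is used for at most one value of $u$, and each coordinate of a node is affected by at most $2(k-1)$ links. So at the end every $b_x(v)$ is a multiple of $k$, and $|b_x(v)|\le1+2(k-1)^2\le2k^2$.

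*Clearing exactly.* Fix $v$. The integers $b_x(v)/k$, for $x\ni v$, sum to zero and have absolute value at most $2k$. Their sum over one side of a cut $(S,S^c)$ is therefore at most $2k\min\{|S|,|S^c|\}$ in absolute value. By the integral max-flow min-cut theorem, they can be cleared by sending at most $2k$ units along each link of type $k\mathbf 1_v$. ∎

**Lemma 12 (absorber).** *Let $1/n\ll p\ll\eta$. Let $G$ be $\eta$-rich and regular, and let $L_0\subseteq X\subseteq G$ with $\Delta(X)\le2pn$. Then there is $A\subseteq G\setminus X$ with $\Delta(A)\le\eta n/10$ such that $A\cup L$ decomposes into Hamilton cycles for every $L\subseteq X$ with $d_L=d_{L_0}$.*

*Proof.* Choose $p\ll\mu_1\ll\mu_2\ll\beta\ll\eta$, and take the directed multigraph from Lemma 11. Since $k\ge3$, each vertex lies in at most $2pn^{k-1}+3n\le3pn^{k-1}$ nodes. So there are $O_k(pn^k)$ arcs, and each vertex lies in the support of $\tau_a$ for $O_k(pn^{k-1})$ arcs $a$.

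*Representing the arcs.* For each arc $a$ we take edge-disjoint graphs $E_a^0,E_a^1$ with $d_{E_a^1}-d_{E_a^0}=\tau_a$.

- If $\tau_a=\mathbf 1_u-\mathbf 1_v$, take $E_a^0=\{Sv\}$ and $E_a^1=\{Su\}$, where $S$ consists of $k-1$ new vertices.
- If $\tau_a=k\mathbf 1_v$, take $E_a^0=Q$ and $E_a^1=Q[v]$, where $Q$ consists of $2k-2$ new vertices.

In both cases $E_a^0\cup E_a^1$ is an extension of the support of $\tau_a$, and each of its edges contains at most one vertex of that support. By Lemma 7 we can embed all these extensions edge-disjointly in $G\setminus X$, so that their union $E$ satisfies $\Delta(E)\le\mu_1n$. We identify them with their images.

*Representing the nodes.* For a node $x$, let $\Omega_x$ be the union of $E_a^0\cup E_a^1$ over all arcs $a$ at $x$, together with the edge $x$ itself if $x$ is not auxiliary. Then $|\Omega_x|=O_k(1)$.

Given $L\subseteq X$ and a set $F$ of arcs, we partition $E\cup L$ into sets $Z_x(L,F)\subseteq\Omega_x$ as follows.

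- Each edge of $L$ goes to its own node.
- If $a\notin F$, then $E_a^0$ goes to the head of $a$ and $E_a^1$ to its tail.
- If $a\in F$, then $E_a^1$ goes to the head of $a$ and $E_a^0$ to its tail.

Apply Lemma 10 to the family of all subgraphs of $\Omega_x$ with the same degree vector as $Z_x(L_0,\emptyset)$. This gives an extension $T_x$ with $O_k(1)$ vertices that is local to $\Omega_x$.

A set $J$ with $|J|<k$ lies in at most $2\mu_1n^{k-|J|}$ edges of $E\cup X$, and each of these edges belongs to at most two sets $\Omega_x$. By locality, there are $O_k(\mu_1n^{k-|J|})$ pairs $(x,f)$ with $f\in T_x$ and $f\cap V(\Omega_x)=J$. So Lemma 7 embeds the $T_x$ edge-disjointly in $G\setminus(X\cup E)$, with union of maximum codegree at most $\mu_2n$. Put $A_0=E\cup\bigcup_xT_x$. Then $\Delta(A_0\cup X)\le2\mu_2n$.

*Forming Hamilton cycles.* Decompose each $T_x\cup Z_x(L_0,\emptyset)$ into the bundles given by Lemma 10. Together these bundles decompose $A_0\cup L_0$, and each has $O_k(1)$ vertices. They are edge-disjoint, so every vertex lies in at most $2\mu_2n^{k-1}$ of them, and every $(k-1)$-set underlies at most $2\mu_2n$ ends.

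The graph $H=G\setminus(A_0\cup X)$ is $\eta/2$-rich, and its degrees differ by at most $2\mu_2n^{k-1}$. By Lemma 8 there is $Y\subseteq H$ with $\Delta(Y)\le\eta n/20$ such that $Y\cup A_0\cup L_0$ decomposes into Hamilton cycles, with each bundle lying on one cycle. Set $A=A_0\cup Y$, so that $\Delta(A)\le\eta n/10$.

*Absorbing $L$.* Let $L\subseteq X$ satisfy $d_L=d_{L_0}$. Put $z_x=1$ on $L\setminus L_0$, $z_x=-1$ on $L_0\setminus L$, and $z_x=0$ elsewhere. Let $F$ be given by Lemma 11.

Equation (4) says exactly that $Z_x(L,F)$ and $Z_x(L_0,\emptyset)$ have the same degree vector. So for every $x$ we can replace the bundles of $T_x\cup Z_x(L_0,\emptyset)$ by bundles of the same shapes that decompose $T_x\cup Z_x(L,F)$. By $(*)$, every cycle remains a Hamilton cycle. The new cycles cover each edge of
$$Y\cup\bigcup_x\big(T_x\cup Z_x(L,F)\big)=A\cup L$$
exactly once, and contain no other edges. ∎

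## 7. Proofs of Theorem 1 and Corollary 2

Theorem 4 leaves a remainder with small vertex degrees, but possibly with large codegrees. The next lemma shows that Lemma 8 still applies to such a remainder.

**Lemma 13.** *Let $\gamma\ll\mu$, and let $R$ be a $k$-graph on $V$ with all vertex degrees at most $\gamma n^{k-1}$. Then each edge of $R$ can be ordered as a one-edge path so that every $(k-1)$-set underlies at most $\mu n$ ends.*

*Proof.* Let $r\ge2$, let $F$ be an $r$-graph with at most $\gamma n^r$ edges, and put $D_r=(r!\gamma)^{1/r}n$. We claim that each edge of $F$ can be assigned to one of its $(r-1)$-subsets so that no subset receives more than $D_r$ edges.

If $F$ is nonempty, then some $(r-1)$-set has codegree in $[1,D_r]$. Otherwise, choosing vertices one at a time within edges would give more than $D_r^r\geq r!|F|$ ordered edges. Assign to this set all edges containing it, delete them, and repeat. This proves the claim.

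Apply the claim to $R$, and let $e\setminus\{a(e)\}$ be the set to which $e$ is assigned. Then, for each vertex $v$, apply the claim to the $(k-1)$-graph $\{e\setminus\{v\}:a(e)=v\}$. Let $e\setminus\{a(e),b(e)\}$ be the set to which $e\setminus\{a(e)\}$ is assigned.

Order $e$ with $a(e)$ first and $b(e)$ last. A $(k-1)$-set $S$ equals $e\setminus\{a(e)\}$ at most $D_k$ times. It equals $e\setminus\{b(e)\}$ at most $D_{k-1}$ times for each choice of $a(e)\in S$. Finally, $D_k+(k-1)D_{k-1}\le\mu n$. ∎

**Proof of Theorem 1.** Let $G$ be as in the theorem, and choose
$$1/n\ll\gamma\ll\mu\ll\beta\ll p\ll\eta.$$
Form $X\subseteq G$ by keeping each edge independently with probability $p$. By Chernoff's bound we may assume that $\Delta(X)\le2pn$, that $X$ is $p^3\eta/2$-rich, and that its vertex degrees differ by at most $\mu n^{k-1}$.

Put $t_0=\lceil\beta n^{k-1}\rceil$. Lemma 8, applied to $X$ with no bundles, gives a subgraph $Y_0\subseteq X$ that is an edge-disjoint union of $t_0$ Hamilton cycles. Let $L_0=X\setminus Y_0$, and take $A$ from Lemma 12.

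The graph $A\cup X=(A\cup L_0)\cup Y_0$ decomposes into Hamilton cycles. Hence $G'=G\setminus(A\cup X)$ is regular, with degree divisible by $k$. It is also $\eta/2$-rich. By Theorem 4 we can remove edge-disjoint Hamilton cycles from $G'$ so as to leave a $kr$-regular graph $R$, where $r$ is an integer and $kr\le\gamma n^{k-1}$.

Order the edges of $R$ by Lemma 13, and regard each as a bundle. Apply Lemma 8 with $H=X$ and $t=t_0+r$. This gives $Y\subseteq X$ such that $R\cup Y$ decomposes into $t_0+r$ Hamilton cycles. Thus $Y$ is $kt_0$-regular, as is $Y_0$. So $L=X\setminus Y$ satisfies $d_L=d_{L_0}$, and $A\cup L$ decomposes into Hamilton cycles.

The three graphs $G'\setminus R$, $R\cup Y$ and $A\cup L$ partition $G$, and each decomposes into Hamilton cycles. ∎

**Proof of Corollary 2.** The conditions are clearly necessary. For sufficiency, put $s=k-\ell$ and $g=\gcd(k,s)$, and let $d$ be the degree of $G$. The number $|E(G)|/(n/s)=sd/k$ is an integer, so $k/g$ divides $d$. Choose $0\le j<g$ with $d\equiv jk/g\pmod k$.

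By Theorem 4, $G$ contains $j$ edge-disjoint tight Hamilton cycles. From each, take the edges whose starting position is divisible by $g$. These edges form a $(k/g)$-regular graph. Sorting them by starting position modulo $s$ splits them into $s/g$ Hamilton $\ell$-cycles.

Remove these $j$ regular graphs from $G$. What remains is $\eta/2$-rich and regular, with degree divisible by $k$. By Theorem 1 it decomposes into tight Hamilton cycles, and each of these splits into $s$ Hamilton $\ell$-cycles. ∎

We have not settled the Bailey–Stevens or wreath conjectures for $n<n_0(k)$, nor determined whether the constant $2/3$ is optimal for $k\ge4$. See [8] for related problems.
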